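\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[prop]{Question}

\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\ra}{\rightarrow}

\title[Derived equivalence and points on K3 surfaces]{Derived equivalent K3 surfaces with and without rational points}
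\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Derived equivalent K3 surfaces share much of their arithmetic. They have equally many points over a finite field \cite{LO}, the same index, and diffeomorphic real loci \cite{HT17}. This led Hassett and Tschinkel to ask:

\begin{ques}[\cite{HT17}] \label{ques:main}
Suppose that the K3 surfaces $X$ and $Y$ are derived equivalent over a field $k$. If $X(k)$ is nonempty, or Zariski dense, must the same hold for $Y(k)$?
\end{ques}

For the existence of points, they gave positive answers
\begin{itemize}
\item over $\bC((t))$, when the monodromy has trace $\neq -2$ \cite[\S 4]{HT17}, or when the surfaces are isotrivial \cite{HT23};
\item over $p$-adic fields, when both surfaces have good reduction, or ADE reduction with $p\ge 7$ \cite[\S 5]{HT17}.
\end{itemize}
The analogous assertion fails for twisted K3 surfaces \cite{ADPZ}, and for torsors under abelian varieties and hyperk\"ahler fourfolds \cite{AAFH}. To our knowledge, no counterexample among K3 surfaces has been given over any field. We show that the answer is negative over $\bQ$.

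\begin{theo} \label{theo:global}
Over every number field $k$ there are derived equivalent K3 surfaces $X$ and $Y$ such that $X(k)$ is Zariski dense and $Y(k)=\emptyset$. The surface $Y$ has points over every completion of $k$, and it has a Brauer--Manin obstruction to the Hasse principle.
\end{theo}

Over local fields our results go the other way. A {\em tame model} of a surface over a $p$-adic field is a regular flat proper model whose special fiber has strict normal crossings support and multiplicities prime to $p$. Strictly semistable models are tame, for every $p$.

\begin{theo} \label{theo:local}
Let $X$ and $Y$ be derived equivalent K3 surfaces over $K$. Then $X(K)\ne\emptyset$ if and only if $Y(K)\neq\emptyset$, in each of these cases:
\begin{enumerate}
\item[(a)] $K=\bC((t))$;
\item[(b)] $K$ is $p$-adic, and $X$ and $Y$ have tame models;
\item[(c)] $K$ is $p$-adic, $X$ has a polarization $h\in\Pic(X)$ of degree twelve, and $Y=M_{(2,h,3)}(X)$.
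\end{enumerate}
\end{theo}

Part (a) settles the existence question over $\bC((t))$. We do not settle it over $p$-adic fields outside cases (b) and (c).

The pair in Theorem~\ref{theo:global} is of type (c). As observed in \cite[\S 2.2]{HT17}, a point of $Y$ yields an effective zero-cycle of degree five on $X$. We arrange that $X$ breaks into two components at one prime, and that a Brauer class counts, modulo six, how many points of a cycle lie on the second component. Reciprocity forces this count to vanish. For a cycle coming from $Y$, it lies between one and five.

After some generalities, we construct the surfaces in Section~\ref{sect:twelve} and the obstruction in Section~\ref{sect:global}. Sections~\ref{sect:spinor} and~\ref{sect:volumes}, which are independent of that construction, prove Theorem~\ref{theo:local} by $p$-adic integration.

\section{Generalities} \label{sect:gen}

Let $X$ be a K3 surface in characteristic zero and $h$ a Galois-invariant primitive ample class. Let $v=(r,ah,s)$ be an isotropic Mukai vector with $r,a>0$ and $\gcd(r,s)=1$. The rank $r$ is prime to the Euler characteristic $r+s$, so $h$-semistable sheaves of class $v$ are stable. Their moduli space $M_v(X)$ is a K3 surface, which varies in a smooth projective family with $(X,h)$. Over the algebraic closure, a universal sheaf induces a derived equivalence \cite{Mukai}, \cite[Ch.~10, 16]{HuyK3}.

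If $h\in \Pic(X)$, $h^2=12$ and $v=(2,h,3)$, then the sheaves $E$ have
$$\deg c_2(E)=5,\quad \chi(E)=5,\quad \chi(E\otimes h)=29.$$
As $5$ and $29$ are coprime, the universal sheaf exists over the ground field \cite[\S 4.6]{HL}. Hence so does the equivalence.

We need the following variant of \cite[\S 1.4]{HT17}.

\begin{lemm} \label{lemm:moduli}
If $Y$ is derived equivalent to $X$ over a $p$-adic field $K$, then $Y\simeq M_v(X)$ over $K$ for some $h$ and $v$ as above.
\end{lemm}
\begin{proof}
Let $v=(r,L,s)$ be the Mukai vector corresponding to a geometric point of $Y$. Let $M\in \Pic(X)$ be the determinant of the object corresponding to $\cO_Y$. Since $\chi(\cO_Y,\cO_y)=1$, we have $\gcd(r,s,L\cdot M)=1$. We arrange $r>0$ and $\gcd(r,s)=1$ by tensoring with powers of $M$, applying the spherical twist in $\cO_X$ if $r=0$, and shifting. Tensoring with the $r$-th power of a sufficiently ample bundle makes $L$ ample.

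We obtain a Hodge isometry $H^2(\bar Y)\simeq v^\perp/v\simeq H^2(M_v(\bar X))$ that is $\ell$-adically Galois equivariant. A unique element of the Weyl group, together with a sign, corrects it to preserve ample cones. The corrected isometry is still equivariant, so the isomorphism given by the Torelli theorem descends to $K$.
\end{proof}

The moduli stack of polarized K3 surfaces is smooth. By Baire's theorem, a pair $(X,h)$ over a $p$-adic field $K$ is therefore a limit of very general pairs over $K$, and these have geometric Picard group $\bZ h$. In a smooth proper family, the existence of points over a fixed finite extension of $K$ is locally constant. So is the integral over those points of a nowhere vanishing relative volume form. We refer to this as {\em passing to Picard rank one}.

\section{K3 surfaces of degree twelve} \label{sect:twelve}

\subsection{Equations}
Let $k$ be a number field, $F_2=k(\sqrt\delta)$ a quadratic extension, $F_3$ a cyclic cubic extension, and $F=F_2F_3$. A bar denotes the involution of $F/F_3$. For $g\in F$ we write $g_1,g_2,g_3$ for its conjugates over $F_2$, and put $N(g)=g_1g_2g_3$. For $g\in F_2$ we put $\Tr(g)=g+\bar g$. The indices $(i,j,l)$ run over the cyclic permutations of $(1,2,3)$.

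Fix $\xi\in F_3\setminus k$ and $c\in k^*$, and set
$$\lambda=c\,\xi\sqrt\delta,\qquad \mu=1+\lambda,\qquad n=\lambda\bar\lambda\in F_3.$$
Then $\mu\bar\mu=1+n$, and the $n_i$ are distinct. The space $\bP^9=\bP_k(F\oplus F_2\oplus F_2)$ has coordinates $y_i,\bar y_i,z,\bar z,z',\bar z'$, permuted by $\Gal(F/k)$ as the notation suggests. Put $t_i=z'+n_iz$ and $\bar t_i=\bar z'+n_i\bar z$. Let $W\subset\bP^9$ be given by
\begin{equation} \label{eqn:W}
z\bar z'=\bar zz',\quad y_jy_l=t_i\bar y_i,\quad \bar y_j\bar y_l=\bar t_iy_i,\quad y_i\bar y_i=t_j\bar t_l.
\end{equation}
This is a twisted linear section of the toric family deforming a hexagon of lines, studied by Altmann and Christophersen \cite{AC}. That hexagon is
$$H_0=W\cap\{z=\bar z=z'=\bar z'=0\},$$
and $\Gal(F/k)=\bZ/6\bZ$ rotates it. Away from $H_0$ we have two morphisms to rational curves,
$$\sigma=z'/z=\bar z'/\bar z,\qquad a=z/\bar z=z'/\bar z'.$$
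Put $b_i=\sigma+n_i$. If $b_i=w_i\bar w_i\neq0$, the fiber of $W$ over $\sigma$ is the Segre threefold $(\bP^1)^3$, parametrized by
\begin{equation} \label{eqn:param}
y_i=\bar\zeta_i\zeta_j\zeta_l/w_i,\qquad z=N(\zeta)/N(w),
\end{equation}
and the conjugate formulas. The function $u_i=y_i/z$ is a coordinate on its $i$-th factor. The fiber over $\sigma=\infty$ is the Segre threefold $z=0$, $y_i=\bar\zeta_i\zeta_j\zeta_l$, $z'=N(\zeta)$.

\begin{lemm} \label{lemm:W}
$W$ is an integral, arithmetically Gorenstein fourfold of degree twelve with $\omega_W=\cO(-2)$. The singular locus of $W\setminus H_0$ has dimension at most one.
\end{lemm}
\begin{proof}
We may extend scalars. Let $R$ be the coordinate ring of the quadric $z\bar z'=\bar zz'$. By (\ref{eqn:W}), the coordinate ring of $W$ is spanned over $R$ by the monomials in two consecutive vertices of the hexagon $y_1,\bar y_2,y_3,\bar y_1,y_2,\bar y_3$. Over the generic point of $R$, (\ref{eqn:param}) gives a torus torsor on which these monomials are distinct characters. So the coordinate ring is free over the Gorenstein domain $R$, with integral generic fiber. Its fiber at the vertex is the Gorenstein ring of $H_0$, and its Hilbert series is $(1+T)(1+4T+T^2)/(1-T)^5$. This proves the first claim.

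Near a point outside $H_0$ we may assume by symmetry that $\bar t_2\bar t_3\ne0$. We can then eliminate $y_2,y_3,z,z'$. This leaves the quadric $\bar t_1y_1=\bar y_2\bar y_3$ in $\bP^5$, which is singular along a line.
\end{proof}

Consider the linear form
$$\Lambda=N(\mu)z'+N(\lambda)(\bar z'-\bar z)+\sum_i\left(\lambda_i\mu_j\mu_l\,y_i+\mu_i\lambda_j\lambda_l\,\bar y_i\right).$$
For $\eta\in F_2^*$ and $C\in F_2$, our surface is
\begin{equation} \label{eqn:X}
X=W\cap\{\Lambda=\eta\Tr(Cz),\ \ \bar\Lambda=\bar\eta\Tr(Cz)\}.
\end{equation}
Over $\sigma=\infty$ we have $\Lambda=N(\psi)$, where $\psi=\mu\zeta+\lambda\bar\zeta$. The substitution $(\zeta_i,\bar\zeta_i)\mapsto(\psi_i,\bar\psi_i)$ has determinant one. So the fiber of $X$ over $\sigma=\infty$ is a second hexagon of lines,
$$H=\{N(\psi)=N(\bar\psi)=0\},$$
again rotated by $\Gal(F/k)$. It is disjoint from $H_0=\{N(\zeta)=N(\bar\zeta)=0\}$, because $\zeta_i,\bar\zeta_i,\psi_i,\bar\psi_i$ have distinct zeros. Thus $X\cap H_0=\emptyset$, and $(\sigma,a)$ is a finite morphism on $X$. If $f$ and $f'$ are the fiber classes of $\sigma$ and $a$, the hyperplane class of $X$ is $h=f+f'$.

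\begin{lemm} \label{lemm:smooth}
For all but finitely many $c$, and for general $(\eta,C)$, the surface $X$ is a smooth K3 surface of degree twelve.
\end{lemm}
\begin{proof}
By Lemma~\ref{lemm:W}, only smoothness needs proof. Let
$$V=W\cap\{\bar\eta\Lambda=\eta\bar\Lambda\}.$$
Its fiber $\bar\eta N(\psi)=\eta N(\bar\psi)$ over $\sigma=\infty$ is smooth. Its fiber over $a=1$ is smooth for general $c$ and $\eta$. To see this, multiply $y,\bar y,z',\bar z'$ by $c^2$, so that $W$ becomes independent of $c$. As $c\ra0$, the form $\Lambda/c^2$ tends to $z'$. The fiber therefore tends to the smooth surface $N(\zeta)/N(w)=N(\bar\zeta)/N(\bar w)$ in the Segre threefold $\sigma=0$.

By Bertini and Lemma~\ref{lemm:W}, any curve of singular points of $V\setminus H_0$ lies in the base locus $\{\Lambda=\bar\Lambda=0\}$. This locus is complete and misses $H_0$. Such a curve would avoid the two smooth fibers, so $\sigma$ and $a$ would both be constant on it. This is impossible, as $(\sigma,a)$ is given by linear forms. Hence $V\setminus H_0$ has finitely many singular points, none of them on $H$.

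As $C$ varies, $X$ moves in a net on $V$ with base locus $H$. So a general $X$ is smooth away from $H$, and at the smooth points of its fiber $H$. At a node of $H$ we have $(z',\bar z')\neq0$. The derivative of $\Lambda-\eta\Tr(Cz)$ transverse to the fiber then varies with $C$, and a general $X$ is smooth there too.
\end{proof}

\subsection{A factorization}
On the fiber of $W$ over a finite value of $\sigma$, write
$$\epsilon\Lambda+\epsilon'\bar\Lambda=Az+A'\bar z+\sum_i(\kappa_iy_i+\kappa_i'\bar y_i).$$
Explicitly,
\begin{align*}
A&=\epsilon N(\mu)\sigma+\epsilon'N(\bar\lambda)(\sigma-1), & \kappa_i&=\epsilon\lambda_i\mu_j\mu_l+\epsilon'\bar\mu_i\bar\lambda_j\bar\lambda_l,\\
A'&=\epsilon N(\lambda)(\sigma-1)+\epsilon'N(\bar\mu)\sigma, & \kappa_i'&=\epsilon\mu_i\lambda_j\lambda_l+\epsilon'\bar\lambda_i\bar\mu_j\bar\mu_l.
\end{align*}
Put $\Pi=N(\lambda\mu)$, $\nu=n_1n_2+n_1n_3+n_2n_3+2N(n)$, and
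$$Q_\sigma(\epsilon,\epsilon')=\Pi\epsilon^2-(\sigma-\nu)\epsilon\epsilon'+\bar\Pi\epsilon'^2.$$
Expanding, with $\lambda\bar\lambda=n$ and $\mu\bar\mu=1+n$, gives
\begin{equation} \label{eqn:kappa}
\begin{aligned}
\kappa_i\kappa_i'&=\epsilon\epsilon'b_i+Q_\sigma,\\
\kappa_1\kappa_2\kappa_3&=\epsilon\epsilon'A+(\epsilon N(\mu)+\epsilon'N(\bar\lambda))Q_\sigma,\\
\kappa_1'\kappa_2'\kappa_3'&=\epsilon\epsilon'A'+(\epsilon N(\lambda)+\epsilon'N(\bar\mu))Q_\sigma.
\end{aligned}
\end{equation}

\begin{lemm} \label{lemm:factor}
Suppose $N(b)\neq0$ and let $(\epsilon:\epsilon')$ be a root of $Q_\sigma$. Then $A$ and the $\kappa_i$ are nonzero, and
$$\epsilon\Lambda+\epsilon'\bar\Lambda=Az\prod_i(1+\kappa_iu_i/A)$$
on the fiber over $\sigma$. For each $i$, distinct roots give distinct values of $\kappa_i/A$. All of this remains true modulo any prime at which $\Pi\bar\Pi N(b)$ is a unit and the data are integral.
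\end{lemm}
\begin{proof}
A root has $\epsilon\epsilon'\neq0$, so the nonvanishing follows from (\ref{eqn:kappa}). For the formula, expand the product using (\ref{eqn:kappa}) together with $y_jy_l=zb_i\bar y_i$ and $y_1y_2y_3=z^2\bar zN(b)$. Finally, the linear forms $A$ and $\kappa_i$ in $(\epsilon,\epsilon')$ have determinant $\mu_j\mu_l\bar\lambda_j\bar\lambda_lb_i$.
\end{proof}

Define
$$\tau=\nu-\Pi\bar\eta/\eta-\bar\Pi\eta/\bar\eta\in k,$$
so that $Q_\sigma(\bar\eta,-\eta)=\eta\bar\eta(\sigma-\tau)$. By Lemma~\ref{lemm:factor}, the fiber of $V$ over $\sigma=\tau$ consists of three surfaces, conjugate over $F_3$. They meet in a single point $P\in W(k)$. For general $\eta$ the roots of $Q_\tau$ are distinct. The form belonging to the other root is then nonzero at $P$, so $\Lambda(P)\neq0$.

Now multiply the factorizations for the two roots $(\epsilon_m:1)$, $m=1,2$, at the generic value of $\sigma$. Since
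$$\Pi A_1A_2=Q_\sigma\bigl(N(\bar\lambda)(\sigma-1),-N(\mu)\sigma\bigr)=N(\bar\lambda\mu b),$$
we get $Q_\sigma(\bar\Lambda,-\Lambda)=z^2N(\bar\lambda\mu b)N(q)$. Here $q_i=\prod_m(1+\kappa_{i,m}u_i/A_m)$ is symmetric in the roots, hence defined over $F$. Restricting to $X$, we find that
\begin{equation} \label{eqn:norm}
(\sigma-\tau)\,\Lambda\bar\Lambda/z^2\ \text{ is a norm from $F(X)$ to $F_2(X)$.}
\end{equation}

\subsection{Cycles of degree five}
From now on $X$ is smooth, and $Y=M_{(2,h,3)}(X)$.

\begin{lemm} \label{lemm:cycle}
Let $K/k$ be an extension such that $F\otimes_kK$ is a field. Let $x_1\in X(K)$, and let $E$ be the sheaf given by a point of $Y(K)$. Then $c_2(E)$ is represented by an effective zero-cycle of degree five containing $x_1$.
\end{lemm}
\begin{proof}
Let $D$ be a divisor on $X_K$. The fiber $H$ consists of six conjugate lines, so $6\mid D\cdot f$. The identity $\bar z/z=N(u/b)$ shows that the fiber $a=0$ is a norm from $X_{KF}$ to $X_{KF_2}$, so $3\mid D\cdot f'$.

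The double dual $G$ of $E$ is a slope semistable bundle with $h^0(G)\ge\chi(G)\geq5$. Its sections vanishing at $x_1$ form a space of dimension at least three. It suffices to find one with finite zero scheme $Z$, for then $c_2(E)=[Z]+[G/E]$.

Suppose a nonzero section vanishes along a divisor $D\neq0$, with finite residual scheme $Z$. Then $D\cdot h\le6$. Hence $D\cdot h\in\{3,6\}$, and $D$ lies in fibers of $\sigma$ or of $a$, so $D^2\le0$. We also have
$$5\ge \deg c_2(G)=D\cdot h-D^2+\deg Z.$$
This forces $D\cdot h=3$. A fiber has degree six, so $D$ is not a sum of fibers. Therefore $D^2=-2$ and $Z=\emptyset$.

There are only finitely many such $D$. For each of them, every nonzero section of $G(-D)$ vanishes nowhere, by what we have just shown. Thus $h^0(G(-D))\le2$. Finitely many planes do not cover a three-dimensional space over $K$.
\end{proof}

\section{Number fields} \label{sect:global}

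\subsection{A Brauer class}
Consider the cyclic algebras
$$\alpha_2=(F_2/k,\,N(b)),\qquad \alpha_3=(F_3/k,\,\sigma-\tau),\qquad \alpha=\alpha_2+\alpha_3.$$
They lie in $\Br(X)$. Indeed, their residues along $\sigma=\infty$ vanish, since the function field of $H$ contains $F$. Every component of the fiber $\sigma=\tau$ has $F_3$ in its function field, since otherwise it would lie in all three conjugate surfaces. Over the odd degree extension $F_3$, the element $b_jb_l=u_i\bar u_i$ is a norm from $F(X)$, where $\bar u_i=\bar y_i/\bar z$. So $\alpha_2=(F/F_3,b_i)$ there for every $i$, and $\alpha_2$ is unramified for finite $\sigma$.

\subsection{Choice of the fields}
Given $k$, take a totally positive nonsquare $\delta\in\cO_k$. Take a prime $\ell$ that splits completely in the normal closure of the field obtained from $F_2$ by adjoining all cube roots of the primes dividing $6N_{k/\bQ}(\delta)$. Let $F_3$ be the compositum of $k$ and the cubic subfield of the $\ell$-th cyclotomic field. Then:
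\begin{itemize}
\item the infinite places split completely in $F$;
\item the places dividing $6\delta$ split in $F_3$;
\item the places ramified in $F_3$ split in $F_2$.
\end{itemize}
Call a place {\em active} if it does not split completely in $F$.

The projective module $\cO_{F_3}/\cO_k$ has rank two, so it has a unimodular element. Lift it to $\xi\in\cO_{F_3}$. At each place inert in $F_3$, both $\xi$ and $\xi^2$ generate the residue field extension.

Let $S$ consist of the places dividing $2\delta$, together with the places not split in $F_2$ at which $\xi_1^2\equiv\xi_2^2\equiv\xi_3^2$. This is a finite nonempty set, and all its places split in $F_3$. At a finite place $v$ we embed $F$ in $\bar k_v$, and write $\|\cdot\|$ for the largest absolute value of a conjugate. Choose $c\in\cO_k$ satisfying Lemma~\ref{lemm:smooth}, divisible only by places of $S$, and such that
\begin{equation} \label{eqn:small}
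\|\lambda\|^3<|8|\min_i|n_i|\quad\text{at every } v\in S.
\end{equation}
This is possible because the two sides scale as $|c|^3$ and $|c|^2$. At places inert in $F_3$, the element $n$ generates the residue field extension, and $\Pi$ and $\bar\Pi$ are units.

\begin{lemm} \label{lemm:hexagon}
Let $L/k_v$ be a finite extension not containing $F$.
\begin{enumerate}
\item A point of $W(L)$ with $|\sigma|\le1$ has $\|y\|\le\|z\|$.
\item A point of $X(L)$ has $|\sigma|\le\max(1,\|\eta\|\,\|C\|)$.
\end{enumerate}
\end{lemm}
\begin{proof}
Scale the coordinates to have largest absolute value one, and reduce them. If (1) fails, the reduction lies on $H_0$. If (2) fails, then $z$, $\bar z$ and the right-hand sides in (\ref{eqn:X}) reduce to zero, so the reduction lies on $H$. The group $\Gal(LF/L)$ is nontrivial and preserves absolute values. It therefore preserves the vertex or open edge of the hexagon containing the reduction. No nontrivial rotation does this.
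\end{proof}

\subsection{Choice of the parameters}

\begin{prop} \label{prop:choice}
There are $\eta$, $C$, a point $x\in X(k)$ with $\sigma(x)\in\cO_k$, and a place $\fp\notin S$ inert in $F$, with uniformizer $\pi$, satisfying the following at all active places $v$:
\begin{enumerate}
\item[(i)] $\|\eta\|\,\|C\|\le1$ for $v\neq\fp$, and $\|\eta\|\,\|C\|=|\pi|^{-1}$ for $v=\fp$;
\item[(ii)] $\|\eta\|\,\|C\|\le\|\lambda\|^3/|2|$ if $v\in S$;
\item[(iii)] $|\tau|>1$ if $v$ ramifies in $F_3$;
\item[(iv)] if $v$ is inert in $F_3$ and $|\tau|\le1$, then $|\Lambda(P)|\ge|z(P)|$, or else $v\neq\fp$ and $|\eta\Tr(Cz(P))|\ge|z(P)|$;
\item[(v)] there is a point $x_1\in X(k_\fp)$ with $|\sigma(x_1)|=|\pi|^{-1}$.
\end{enumerate}
The pair $(X,x)$ may be taken in any dense open subset of the total space of the family (\ref{eqn:X}).
\end{prop}
\begin{proof}
For $s\in k$ the element $w=s+\lambda$ has $w\bar w=s^2+n$. So (\ref{eqn:param}), with $\zeta\in F^*$, gives a point $x\in W(k)$ with $\sigma(x)=s^2$. For $\rho\in k$ put
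$$\eta=\Lambda(x),\qquad C=(\tfrac12+\rho\sqrt\delta)/z(x).$$
Then $x\in X(k)$, and $C$ runs through all solutions of $\Tr(Cz(x))=1$. The triples $(s,\zeta,\rho)$ dominate the total space. We choose $s$, $\zeta$ and $\rho$ in turn from Zariski dense sets, which proves the last assertion. In particular we may assume that $X$ is smooth, $\Lambda(P)\neq0$, and $Q_{s^2}$ has distinct roots.

{\em Choice of $s$.} Take $s\in\cO_k$ close to zero at the places of $S$ and at those ramified in $F_3$. Lemma~\ref{lemm:hexagon} gives $\|\eta\|\le\|z(x)\|$ at all active places.

At an active $v\in S$ we have $|y_i|^2=|y_i\bar y_i|=|z|^2|b_jb_l|$. Thus $\|y(x)\|\le\|\lambda\|^2|z(x)|$, and the formula for $\Lambda$ gives
\begin{equation} \label{eqn:eta}
\|\eta\|\le\|\lambda\|^3\,|z(x)|.
\end{equation}

{\em Choice of $\zeta$.} A place ramified in $F_3$ splits in $F_2$. At such a place take $(\zeta,\bar\zeta)$ close to $(0,1)$. Then $x$ is close to the point whose only nonzero coordinate is $\bar z$. At that point $\Lambda\neq0=\bar\Lambda$. So $\bar\eta/\eta$ is small, which gives (iii).

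We also arrange that
\begin{equation} \label{eqn:primitive}
\|\eta\|=\|z(x)\|\quad\text{at every place inert in }F_3.
\end{equation}
At such a place the $b_i=s^2+n_i$ are units. Suppose that (\ref{eqn:primitive}) fails and that the discriminant of $Q_{s^2}$ is a unit. Then both forms of Lemma~\ref{lemm:factor} vanish at the reduction of $x$. An element of the local Galois group fixes the two roots and permutes the three factors cyclically. So all three factors of both forms vanish, contrary to that lemma.

Only the finitely many inert places dividing the discriminant remain. At each of them put $\zeta=1+g\sqrt\delta$, with $g$ in the completion of $\cO_{F_3}$. The reduction of $\Lambda(x)$ is a nonzero polynomial of degree at most three in the coordinates of $g$. The residue field has at least five elements, so some $g$ makes $\Lambda(x)$ a unit. Weak approximation provides $\zeta\in F$ meeting these finitely many conditions.

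{\em Choice of $\fp$.} The $k$-variety
$$\{\zeta'\in F:\ N(\mu\zeta'+\lambda\bar\zeta')=\eta\}$$
is a torsor under a torus. The cubic form $\Theta(\zeta')=\Tr(\sqrt\delta\,N(\zeta')/z(x))$ does not vanish identically on it. Otherwise $\Theta$ would be proportional to the irreducible form $\bar\eta N(\psi)-\eta N(\bar\psi)$, whose mixed coefficients $\kappa_i$ are nonzero. By Chebotarev and Lang--Weil, we can choose $\fp\notin S$ inert in $F$ at which the torsor has a residue field point with $\Theta\neq0$. We also require that $\eta$, $z(x)$ and $\Lambda(P)/z(P)$ be units at $\fp$.

{\em Choice of $\rho$.} We impose one nonempty open condition at each active place.
\begin{itemize}
\item At $\fp$, we require $|\rho|=|\pi|^{-1}$.
\item At $v\in S$, we require $\|C\|\le1/|2z(x)|$. By (\ref{eqn:eta}) and (\ref{eqn:small}), this gives (i) and (ii).
\item At the other active places, we require $\|C\|\le1/\|z(x)\|$. This gives (i). It is possible because the trace form of $F_2/k$ is unimodular there.
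\item At the finitely many inert places where the first alternative of (iv) fails, we require in addition that $|\Tr(Cz(P))|=\|z(P)\|/\|z(x)\|$. This is possible: an integral linear functional can take the value one on a given primitive vector and a unit value on another. When $|\tau|\le1$ we have $|\eta|=|\bar\eta|$, so (\ref{eqn:primitive}) gives (iv).
\end{itemize}
At almost all places these conditions hold for every integral $\rho$. Strong approximation for $\bG_a$, away from the infinite places, gives infinitely many $\rho\in k$.

It remains to check (v). Put $1/\sigma=\pi r$ with $r$ a unit of $k_\fp$, and let $\beta_i\equiv1$ be the square root of $1+n_i/\sigma$. The formulas
$$y_i=\bar\zeta'_i\zeta'_j\zeta'_l/\beta_i,\qquad z'=N(\zeta')/N(\beta),\qquad z=\pi rz'$$
define points of $W$. Modulo $\fp$, equation (\ref{eqn:X}) becomes
$$N(\mu\zeta'+\lambda\bar\zeta')=r\,(\pi\rho)\,\eta\,\Theta(\zeta').$$
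By the choice of $\fp$ this has a solution $(\zeta',r)$ with both sides nonzero. The solution is smooth. Indeed, the derivative in $r$ spans the line through $\eta$, and the derivative in $\zeta'$ surjects onto the quotient by that line. Hensel's lemma gives $x_1$.
\end{proof}

\subsection{Local invariants}
Fix the data of Proposition~\ref{prop:choice}. For a closed point $x'$ of $X_{k_\fp}$ of degree $d\le5$, put
$$m(x')=d\cdot\max(0,-\ord\sigma(x')),\qquad\text{where }\ord\pi=1.$$
This is an integer, and $0\le m(x')\le d$ by Lemma~\ref{lemm:hexagon}.

\begin{prop} \label{prop:invariants}
For each $v\neq\fp$ there is a class $a_v\in\Br(k_v)$ whose restriction is $\alpha(x')$, for every point $x'$ of $X$ over a finite extension $L/k_v$. For a closed point $x'$ of $X_{k_\fp}$ of degree at most five, the corestriction of $\alpha(x')$ has invariant $\pm m(x')/6$, with a sign independent of $x'$.
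\end{prop}
\begin{proof}
We may assume that $v$ is active and $F\not\subset L$. By continuity, we may assume that $x'$ avoids any given proper closed subset. Suppose first that $|\sigma|\le1$ at $x'$. For $v\neq\fp$ this is automatic, by (i) and Lemma~\ref{lemm:hexagon}.

{\em The class $\alpha_2(x')$ vanishes.} We may assume $F_2\not\subset L$. Then $|y_i|=|\bar y_i|$ and $|z|=|\bar z|$, so
$$|b_jb_l|=|u_i|^2.$$
If $v\notin S$, then $LF/L$ is unramified, and the $n_i$ are not all congruent. So some $b_i$ is a unit, all the $b_i$ have even valuation, and $N(b)$ is a norm.

If $v\in S$, we have $|u_i|\le\max(|\sigma|,\|\lambda\|^2)$. Equation (\ref{eqn:X}) gives
$$|\sigma|\le\max\bigl(\|\lambda\|^3,\ \|\lambda\|\,|\sigma|,\ \|\eta\|\,\|C\|\bigr).$$
By (ii) and (\ref{eqn:small}), $|\sigma|<|4n_i|$. Hence each $b_i/n_i$ is a square in $L$. As $N(n)=N(\lambda)N(\bar\lambda)$ is a norm, so is $N(b)$.

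{\em The class $\alpha_3(x')$ is constant.} We may assume $F_3\not\subset L$, so $v\nmid3$. If $|\tau|>1$, then $1-\sigma/\tau$ is a cube, and $\alpha_3(x')=(F_3/k,-\tau)$.

Suppose $|\tau|\le1$. Then $v$ is inert in $F_3$, by (iii), and $|\eta|=|\bar\eta|$. We claim that $\alpha_3(x')=0$, that is, that the valuation of $\sigma-\tau$ in $L$ is divisible by three. We may assume $|\sigma-\tau|<1$. The reduction of $x'$ then lies on one of the three surfaces of Lemma~\ref{lemm:factor} for the root $(\bar\eta:-\eta)$. Since $\Gal(LF/L)$ permutes them transitively, it lies on all three. Thus $x'$ and $P$ have the same reduction, at which $z$ and $\bar z$ are nonzero.

Normalize $z=1$. Either alternative in (iv) now shows that $\Lambda(x')$ is a unit; for the second, use (\ref{eqn:X}) and (i). Then $\bar\Lambda(x')$ is a unit too. The claim follows from (\ref{eqn:norm}), as $LF/L$ is unramified.

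At $\fp$ we have $|\eta|=|\bar\eta|$, so $|\tau|\le1$. Thus $\alpha(x')=0$ when $|\sigma|\le1$. When $|\sigma|>1$, the norms to $k_\fp$ of $N(b)$ and $\sigma-\tau$ have valuations $-3m(x')$ and $-m(x')$. The invariant is then $m(x')(\frac12\pm\frac13)$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:global}}
The surfaces $X$ and $Y$ are derived equivalent over $k$, by Section~\ref{sect:gen}. Since $m(x)=0$, reciprocity at the rational point $x$ gives
$$\sum_{v\neq\fp}\inv_va_v=0.$$
Let $(y_v)$ be an adelic point of $Y$, and let $E_v$ be the corresponding sheaves. For $v\ne\fp$ we have $\alpha(c_2(E_v))=5a_v$. By Lemma~\ref{lemm:cycle}, $c_2(E_\fp)$ is represented by an effective cycle $Z$ of degree five containing $x_1$. As $m(x_1)=1$, we have $1\le m(Z)\le5$. Therefore
$$\sum_v\inv_v\alpha(c_2(E_v))=\pm\frac{m(Z)}6\neq0\in\bQ/\bZ.$$
By reciprocity, $(y_v)$ does not come from a rational point. So $Y(k)=\emptyset$. The sum is the Brauer--Manin pairing of $(y_v)$ with the image of $\alpha$ in $\Br(Y)$ under the second Chern class of the universal sheaf.

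The surface $Y$ has points at the real places by \cite[\S 3]{HT17}, and at the finite places by Theorem~\ref{theo:local}(c).

Finally we prove density. By Merel's theorem \cite{Merel}, a single integer $M$ kills the rational torsion of all elliptic curves over $k$. Consider the pairs $(X,x')$ such that the fibers of $\sigma$ and $a$ through $x'$ are smooth, and $M(6x'-h)$ is nontrivial on each of them. These form a dense open set, and we choose $(X,x)$ in it. The $\sigma$-fiber through $x$ has infinitely many rational points, almost all in this open set. So infinitely many $a$-fibers have infinitely many rational points. \qed

\section{Degree twelve over $p$-adic fields} \label{sect:spinor}

We prove Theorem~\ref{theo:local}(c). The related identity $\mathbb L([X]-[Y])=0$ for general complex pairs is due to Hassett and Lai \cite{HaLa}; see also \cite{IMOU}.

\subsection{The spinor model}
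Pass to Picard rank one. We use Mukai's description of a general K3 surface of degree twelve; see \cite[\S\S 2, 4]{IM}. The ten quadrics containing $X$ satisfy a unique quadratic relation, which defines a nondegenerate quadratic form. Let $\Sigma^\pm\subset\bP(S^\pm)$ be the two families of its maximal isotropic subspaces, in the dual half-spin representations. There is a canonical embedding of $X$ as $\Sigma^+\cap\bP(U)$, with $\dim U=8$, and geometrically $Y\simeq\Sigma^-\cap\bP(U^\perp)$.

The form has trivial discriminant, since $X$ maps into one of the two families. It has trivial Clifford invariant, since the spinor line bundle restricts to $h\in\Pic(X)$. Over a $p$-adic field it is therefore split, and $S^\pm$ and $U$ are defined over $K$. The description of $Y$ descends to $K$ because $\Aut(\bar Y)$ is trivial.

\subsection{Fourier transform}
Let $\pi$ be a uniformizer and $q$ the order of the residue field. The nonzero pure spinors in $S^\pm$ form a single orbit of $\operatorname{Spin}_{10}(K)$. This orbit carries an invariant measure $m^\pm$. Since $\omega_{\Sigma^\pm}=\cO(-8)$, the measure is homogeneous of degree eight: scaling a set by $\pi$ multiplies its measure by $q^{-8}$. In particular, it is locally finite on $S^\pm$.

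The Fourier transform of $m^+$ is an invariant distribution on $S^-$, homogeneous of degree $16-8=8$. The spinors that are not pure form finitely many open orbits. On these, invariant distributions are multiples of Haar measure, and have degree sixteen. Distributions supported at the origin have degree zero. Hence the Fourier transform of $m^+$ is a nonzero multiple of $m^-$.

Choose lattices $M$ in $U$ and $M'$ in a complement of $U$. The dual of $\pi^{-a}M\oplus M'$ is $\pi^aM^\vee\oplus M'^\vee$, where $M'^\vee$ is a lattice in $U^\perp$. Plancherel's formula and homogeneity give
$$m^+(\pi^{-a}M\oplus M')=\gamma\cdot m^-(M^\vee\oplus\pi^{-a}M'^\vee),$$
with $\gamma\neq0$ independent of $a$.

If $X(K)=\emptyset$, then by compactness the pure spinors in $U\oplus M'$ are bounded. The left side is then constant for large $a$. If $X(K)\neq\emptyset$, each increase of $a$ adds a nonempty open set of pure spinors, so the left side is strictly increasing. The right side detects $Y(K)$ in the same way. \qed

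\section{Tame models and Laurent series} \label{sect:volumes}

Let $X$ and $Y$ be derived equivalent over a $p$-adic field $K$. Write $Y=M_v(X)$ as in Lemma~\ref{lemm:moduli}. Fix a symplectic form $\omega$ on $X$, and give $Y$ the form induced from it by Mukai's construction. For a finite extension $L/K$ and a symplectic variety of dimension $2g$, we write $\vol$ for the integral of $|\omega^g/g!|_L$ over the $L$-points. The Haar measure gives $\cO_L$ mass one.

\subsection{Hilbert schemes}
The next result needs no hypothesis on the reduction. Its first step follows the use of Tate duality in $p$-adic integration by Groechenig, Wyss and Ziegler \cite{GWZ}, and the $\chi$-independence theorems of \cite{COW,GWZ2}.

\begin{prop} \label{prop:hilb}
For every $m\geq1$ there is an integer $n>1$ with $n\equiv1\pmod m$ such that
$$\vol X^{[n]}(L)=\vol Y^{[n]}(L)\quad\text{for all finite } L/K.$$
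\end{prop}
\begin{proof}
Let $h^2=2d$. Let $w=(0,jh,\chi_0)$, with $j>0$, be the primitive vector orthogonal to $v$. We may assume $2(d+2)\mid m$, and we take $n=1+d(jm)^2$. This is odd.

Fix $L$ and pass to Picard rank one. Then $\Pic(\bar Y)=\bZ h'$ with $h'^2=2d$. The classes $mh$ and $mh'$ come from line bundles over $K$, because their descent obstructions are killed by $\chi(h)=d+2$.

{\em Step 1.} Let $M^\circ_\chi$ be the moduli space of line bundles of Euler characteristic $\chi$ on smooth curves $\Gamma\in|jmh|$. These curves have genus $n$. Let $\ob(x)\in\Br(L)=\bQ/\bZ$ be the obstruction to representing $x\in M^\circ_\chi(L)$ by a sheaf. Put
$$I_X(\chi)=\int_{M_\chi^\circ(L)}e^{2\pi i\ob(x)}\,|\omega^n/n!|.$$
We use this for $\chi=-1$ and for $\chi=m\chi_0$. In both cases $M_\chi^\circ$ is open in a projective variety with symplectic singularities \cite[Th.~6.2]{KLS}, so the integral converges absolutely.

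The fibration $M^\circ_\chi\ra|jmh|$ is Lagrangian. Its vertical and horizontal tangent spaces $H^1(\cO_\Gamma)$ and $H^0(K_\Gamma)$ are paired by Serre duality. So the measure is the product of a measure on the base and a translation invariant measure on the fibers, both independent of $\chi$.

By Lichtenbaum's theorem \cite{Lich}, the image of $\ob$ on $\Pic^0_\Gamma(L)$ has order equal to the period of $\Gamma$. If the period exceeds one, the integral over the fiber vanishes. If the period is one, $\ob$ factors through the degree. It vanishes in the coprime degrees $n$ (where $\chi=1$) and $2n-2$, hence identically. The integral over the fiber is then $\vol\Pic^0_\Gamma(L)$. Thus $I_X(\chi)$ is independent of $\chi$.

For $\chi=-1$ we have $\ob=0$. The spherical twist in $\cO_X$, applied to $I_Z(jmh)$, gives a symplectic birational map from $X^{[n]}$ to $M^\circ_{-1}$. Therefore
$$I_X(m\chi_0)=\vol X^{[n]}(L).$$
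The same reasoning applies to $Y$.

{\em Step 2.} The equivalence $D^b(\bar X)\simeq D^b(\bar Y)$ takes $v$ to $(0,0,1)$. After a shift and a twist, it takes $w$ to $w'=(0,jh',\chi_0')$ with $\chi'_0\neq0$. By \cite[Cor.~1.3]{BM}, there is an equivalence or anti-equivalence $\Psi$ taking a general stable sheaf of class $w$ to a stable sheaf of class $w'$.

Take $m$ general such sheaves. They are line bundles on smooth curves meeting transversally, and so are their images. A general iterated extension of them is a line bundle on the nodal union of the curves. As $\Psi$ is bijective on extension groups, the same holds for its image. These properties are open, and line bundles on nodal curves deform to line bundles on smooth curves. So $\Psi$ induces a birational map between the spaces $M^\circ$ for $mw$ and $mw'$.

The only Hodge isometries of the transcendental lattice are $\pm1$, so $\Psi$ acts on it as Mukai's isometry, up to sign. Hence $\Psi$ preserves the symplectic forms up to sign \cite[Appendix]{BB}, and its action on cohomology is Galois equivariant.

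By \cite[Th.~1.4]{BB}, the group of cohomologically trivial autoequivalences of $\bar X$ is the product of $\bZ$, generated by the double shift, and a free group. The free group is generated by squares of twists in spherical bundles. These bundles are determined by their Mukai vectors, so Galois acts trivially on the group. Thus $\gamma\mapsto\Psi^{-1}\Psi^\gamma$ is a homomorphism with finite image to a torsion-free group, and is trivial.

The kernel of $\Psi$ therefore descends to $L$, after twisting by a class $\beta\in\Br(L)$. The birational map is defined over $L$, and $\ob(\Psi x)=\pm\ob(x)+\beta$. It follows that $|I_X(m\chi_0)|=|I_Y(m\chi_0')|$. Step 1 completes the proof.
\end{proof}

To use this, sort the reduced subschemes of $X$ by their \'etale algebras. The Pfaffian of the trace of a two-form contributes the discriminant $\mathfrak d$, so
\begin{equation} \label{eqn:exp}
\sum_n\vol X^{[n]}(L)\,T^n=\exp\sum_{L'/L}\frac{|\mathfrak d_{L'/L}|_L}{|\Aut(L'/L)|}\,\vol X(L')\,T^{[L':L]}.
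\end{equation}
The sum is over isomorphism classes of finite field extensions. Let $q$ be the order of the residue field of $L$. By Serre's mass formula \cite{Serre}, the weights $|\mathfrak d|/|\Aut|$ of the extensions with ramification index $i$ and residue degree $f$ add up to $q^{-f(i-1)}/f$.

\subsection{Volumes from a tame model}
Assume now that $X$ and $Y$ have tame models. Let $\cX$ be the model of $X$, with special fiber $\cX_0=\sum N_jE_j$. Let $A_j$ be the order of $\omega$ along $E_j$, as a section of $\omega_{\cX/\cO_K}(\cX_{0,\mathrm{red}}-\cX_0)$. Let $N$ be the least common multiple of the $N_j$, and let $\nu$ be the minimum of the $A_j/N_j$, both taken over the two models.

Let $L/K$ have ramification index $e$ and residue field $\mathbb F_q$. A point of $X(L)$ has contact orders $\mathbf m=(m_j)$ with the $E_j$, where $\sum m_jN_j=e$. Its leading term lies in the torus bundle of normal directions over the corresponding open stratum. The uniformizer $\pi_K$ maps this bundle to $\bG_m$, and the leading term lies in the fiber $\tilde E_{\mathbf m}$ over the residue of $\pi_K/\pi_L^e$. By tameness this fiber is a smooth surface. It depends only on the class of the residue modulo $N$-th powers. Hensel's lemma gives the usual formula
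\begin{equation} \label{eqn:vol}
\vol X(L)=\sum_{\mathbf m}q^{-2-\sum m_jA_j}\,\#\tilde E_{\mathbf m}(\mathbb F_q).
\end{equation}
Put $V_X(L)=q^{e\nu}\vol X(L)$. Let $a_X(e)\in[0,\infty]$ be the minimum of $\sum m_jA_j-e\nu$ over the $\mathbf m$ whose stratum is nonempty. By Lang--Weil,
\begin{equation} \label{eqn:LW}
V_X(L)=q^{-a_X(e)}\bigl(c_X(L)+O(q^{-1/2})\bigr).
\end{equation}
Here $c_X(L)$ counts the fixed points of Frobenius on a set of bounded size, namely the geometric components of the surfaces attaining the minimum. All implied constants may depend on $e$, but not otherwise on $L$. Put $a(e)=\min(a_X(e),a_Y(e))$, and note that $a(e)=0$ when $N\mid e$.

\subsection{Proof of Theorem~\ref{theo:local}(b)}
We show that $\vol X(K)=\vol Y(K)$. Put
$$\Delta(L)=V_X(L)-V_Y(L),\qquad \varepsilon=1/(2N\cdot N!).$$
We prove, by induction on $b\in\varepsilon\bZ_{\ge0}$, that
\begin{equation} \label{eqn:induction}
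\Delta(L)=O(q^{-b})\quad\text{for every fixed }e.
\end{equation}
This suffices. Indeed, let $K_f/K$ be unramified of degree $f$. By (\ref{eqn:vol}), $\Delta(K_f)$ is a linear combination of $f$-th powers of nonzero complex numbers. If it decays faster than every exponential, it vanishes for all $f\geq1$.

The case $b=0$ follows from (\ref{eqn:LW}). Assume (\ref{eqn:induction}) for $b$. Fix $e$, let $q$ be large, and put
$$\theta=\min_{i\ge1}\frac{i-1+a(ei)}{i}.$$
Then $0\le\theta\le1-1/N$. The minimum is attained at some $i_0\le N$, so $\theta\in\varepsilon\bZ$. Define
$$g_X(i,f)=q^{\theta if}\sum_{L'}\frac{|\mathfrak d_{L'/L}|_L}{|\Aut(L'/L)|}\,V_X(L'),$$
where $L'/L$ has ramification index $i$ and residue degree $f$. The mass formula and (\ref{eqn:LW}) show that each $g_X(i,f)$ is bounded, and likewise for $Y$.

There is an $f_0$, depending only on $e$, such that $g_X(i_0,f_0)+g_Y(i_0,f_0)$ is bounded below by a positive constant. To see this, recall that the mass formula is an integral over Eisenstein polynomials, whose constant terms are uniformly distributed. For a proportion at least $1/N$ of the mass, $\pi_L/\pi_{L'}^{i_0}$ therefore reduces to an $N$-th power. For those $L'$, the surfaces in (\ref{eqn:vol}) descend to $\mathbb F_q$. A suitably divisible $f_0$ makes all their components rational.

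Choose $n\equiv1\pmod{i_0f_0}$ as in Proposition~\ref{prop:hilb}. Let $\Phi(g)$ be the coefficient of $T^n$ in $\exp\sum g(i,f)T^{if}$. This is a polynomial with nonnegative coefficients, and $\Phi(g_X)=\Phi(g_Y)$ by (\ref{eqn:exp}). Integrating its gradient along the segment from $g_Y$ to $g_X$ gives
\begin{equation} \label{eqn:linear}
\sum_{if\le n}\phi(i,f)\,\bigl(g_X(i,f)-g_Y(i,f)\bigr)=0,
\end{equation}
with bounded $\phi(i,f)\ge0$. Moreover $\phi(1,1)$ is bounded below by a positive constant, because $\partial\Phi/\partial g(1,1)$ contains the monomial $g(i_0,f_0)^{(n-1)/i_0f_0}$. Note that $g_X(1,1)-g_Y(1,1)=q^\theta\Delta(L)$.

If $b<\theta$, then $\Delta(L)=O(q^{-\theta})=O(q^{-b-\varepsilon})$, as required. So suppose $b\ge\theta$. The inductive hypothesis gives
$$g_X(i,f)-g_Y(i,f)=O\bigl(q^{f(\theta-b-(i-1)(1-\theta))}\bigr).$$
For $i\ge2$ this is $O(q^{\theta-b-\varepsilon})$. If $b>\theta$, the same holds for $i=1$ and $f\ge2$. In that case (\ref{eqn:linear}) gives $\Delta(L)=O(q^{-b-\varepsilon})$.

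It remains to treat $b=\theta$. Let $L_f/L$ be unramified of degree $f$. By (\ref{eqn:LW}),
$$g_X(1,f)-g_Y(1,f)=c(f)/f+O(q^{-\varepsilon}).$$
Here $c(f)=c_X(L_f)-c_Y(L_f)$, where we omit the term for a surface with $a_X(e)>\theta$ or $a_Y(e)>\theta$, respectively. The integer $c(f)$ depends only on $\gcd(f,f_1)$, for some $f_1$ depending only on $e$. We must show that $c(1)=0$ for large $q$.

Suppose not. Replace $L$ by $L_f$, for the largest $f\mid f_1$ with $c(f)\neq0$. Then every $c(f)$ equals either $c(1)$ or zero. So the leading terms in (\ref{eqn:linear}) all have the same sign, and the first is bounded away from zero. This is impossible for large $q$, and the induction is complete. \qed

\subsection{Proof of Theorem~\ref{theo:local}(a)}
Suppose that $X$ has a $\bC((t))$-point and $Y$ has none. Choose projective strict normal crossings models over $\bC[[t]]$. The special fiber for $Y$ has no component of multiplicity one.

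Consider the models, their components, the point, a Fourier--Mukai kernel, and finitely many \'etale charts covering the special fibers in which $t$ is a monomial. All of these are defined over a finitely generated $\bZ[t]$-subalgebra $R\subset\bC[[t]]$. After inverting some nonzero $r\in tR$, the fibers are derived equivalent K3 surfaces.

By the Ax--Kochen principle \cite{AK}, for all large $p$ there is a homomorphism from $R$ to the ring of integers of a finite unramified extension $K/\bQ_p$, sending $t$ to $p$ and $r$ to a nonzero element. Base change gives derived equivalent K3 surfaces over $K$, with normal crossings models of the same multiplicities. These models are tame for large $p$. The first surface has a $K$-point and the second does not, contradicting part (b). \qed

\begin{thebibliography}{IMOU20}

\bibitem[AAFH21]{AAFH}
N.~Addington, B.~Antieau, S.~Frei, and K.~Honigs.
\newblock Rational points and derived equivalence.
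\newblock {\em Compos. Math.}, 157:1036--1050, 2021.

\bibitem[AC10]{AC}
K.~Altmann and J.~A. Christophersen.
\newblock Deforming Stanley--Reisner schemes.
\newblock {\em Math. Ann.}, 348:513--537, 2010.

\bibitem[ADPZ17]{ADPZ}
K.~Ascher, K.~Dasaratha, A.~Perry, and R.~Zhou.
\newblock Rational points on twisted K3 surfaces and derived equivalences.
\newblock In {\em Brauer groups and obstruction problems}, Progr. Math. 320, pages 13--28. Birkh\"auser, 2017.

\bibitem[AK65]{AK}
J.~Ax and S.~Kochen.
\newblock Diophantine problems over local fields I.
\newblock {\em Amer. J. Math.}, 87:605--630, 1965.

\bibitem[BB17]{BB}
A.~Bayer and T.~Bridgeland.
\newblock Derived automorphism groups of K3 surfaces of Picard rank 1.
\newblock {\em Duke Math. J.}, 166:75--124, 2017.

\bibitem[BM14]{BM}
A.~Bayer and E.~Macr\`{\i}.
\newblock MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations.
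\newblock {\em Invent. Math.}, 198:505--590, 2014.

\bibitem[COW24]{COW}
F.~Carocci, G.~Orecchia, and D.~Wyss.
\newblock BPS invariants from $p$-adic integrals.
\newblock {\em Compos. Math.}, 160, 2024.

\bibitem[GWZ]{GWZ2}
M.~Groechenig, D.~Wyss, and P.~Ziegler.
\newblock $\chi$-independence for K3-surfaces via $p$-adic integration.
\newblock Preprint.

\bibitem[GWZ20]{GWZ}
M.~Groechenig, D.~Wyss, and P.~Ziegler.
\newblock Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration.
\newblock {\em Invent. Math.}, 221:505--596, 2020.

\bibitem[HL10]{HL}
D.~Huybrechts and M.~Lehn.
\newblock {\em The geometry of moduli spaces of sheaves}.
\newblock Cambridge University Press, second edition, 2010.

\bibitem[HL18]{HaLa}
B.~Hassett and K.-W. Lai.
\newblock Cremona transformations and derived equivalences of K3 surfaces.
\newblock {\em Compos. Math.}, 154:1508--1533, 2018.

\bibitem[HT17]{HT17}
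B.~Hassett and Yu.~Tschinkel.
\newblock Rational points on K3 surfaces and derived equivalence.
\newblock In {\em Brauer groups and obstruction problems}, Progr. Math. 320, pages 87--113. Birkh\"auser, 2017.
\newblock arXiv:1411.6259.

\bibitem[HT23]{HT23}
B.~Hassett and Yu.~Tschinkel.
\newblock Equivariant derived equivalence and rational points on K3 surfaces, 2023.
\newblock arXiv:2205.14470.

\bibitem[Huy16]{HuyK3}
D.~Huybrechts.
\newblock {\em Lectures on K3 surfaces}.
\newblock Cambridge University Press, 2016.

\bibitem[IM04]{IM}
A.~Iliev and D.~Markushevich.
\newblock Elliptic curves and rank-2 vector bundles on the prime Fano threefold of genus 7.
\newblock {\em Adv. Geom.}, 4:287--318, 2004.
\newblock arXiv:math/0209094.

\bibitem[IMOU20]{IMOU}
A.~Ito, M.~Miura, S.~Okawa, and K.~Ueda.
\newblock Derived equivalence and Grothendieck ring of varieties: the case of K3 surfaces of degree 12 and abelian varieties.
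\newblock {\em Selecta Math.}, 26, 2020.

\bibitem[KLS06]{KLS}
D.~Kaledin, M.~Lehn, and Ch.~Sorger.
\newblock Singular symplectic moduli spaces.
\newblock {\em Invent. Math.}, 164:591--614, 2006.

\bibitem[Lic69]{Lich}
S.~Lichtenbaum.
\newblock Duality theorems for curves over $p$-adic fields.
\newblock {\em Invent. Math.}, 7:120--136, 1969.

\bibitem[LO15]{LO}
M.~Lieblich and M.~Olsson.
\newblock Fourier--Mukai partners of K3 surfaces in positive characteristic.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 48:1001--1033, 2015.

\bibitem[Mer96]{Merel}
L.~Merel.
\newblock Bornes pour la torsion des courbes elliptiques sur les corps de nombres.
\newblock {\em Invent. Math.}, 124:437--449, 1996.

\bibitem[Muk87]{Mukai}
S.~Mukai.
\newblock On the moduli space of bundles on K3 surfaces. I.
\newblock In {\em Vector bundles on algebraic varieties (Bombay, 1984)}, pages 341--413. Tata Inst. Fund. Res., 1987.

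\bibitem[Ser78]{Serre}
J.-P. Serre.
\newblock Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A}, 286:1031--1036, 1978.

\end{thebibliography}

\end{document}
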